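\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}{\nabla_{\mathrm{ang}}}

\begin{document}
\title[Nonradial intercritical wave equation]{Global well-posedness and scattering for the nonradial intercritical wave equation with angular regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defocusing wave equation, with any power strictly between the conformal and the energy-critical one, is globally well-posed and scattering for large, nonradial data of critical regularity. The data are required to have one angular derivative in the critical Sobolev space when $d\geq4$, and two when $d=3$. When $d\ge4$, we also show that an arbitrary datum in the critical space almost surely gives a global solution after its spherical harmonics are rotated at random.
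\end{abstract}

\maketitle

\section{Introduction}
This paper concerns large solutions, without any symmetry, to
\begin{equation}\label{nlw}
u_{tt}-\Delta u+|u|^{p-1}u=0,\qquad u[0]:=(u(0),u_t(0))=(u_0,u_1),\qquad u:\R\times\R^d\to\R,
\end{equation}
where $d\ge3$ and $\frac4{d-1}<p-1<\frac4{d-2}$. We keep this range of $p$ throughout. Write $\cH^\sigma=\dot H^\sigma\times\dot H^{\sigma-1}$. The rescaling
\begin{equation}\label{scaling}
u(t,x)\mapsto\lambda^{\frac2{p-1}}u(\lambda t,\lambda x)
\end{equation}
maps solutions to solutions and preserves the $\cH^s$ norm of the data, where
\[
s=s_c=\frac d2-\frac2{p-1}\in\Big(\frac12,1\Big).
\]
No conserved quantity is known at this regularity. It is conjectured that every datum in $\cH^s$ gives a global solution that scatters. Dodson \cite{D3,D23} proved this for radial data, that is, for data annihilated by the vector fields $\Omega_{ij}=x_i\partial_j-x_j\partial_i$. Our main result replaces the condition $\Omega u[0]=0$ by $\Omega u[0]\in\cH^s$.

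\begin{theorem}\label{main}
Let $k=1$ if $d\ge4$ and $k=2$ if $d=3$. Suppose that
\begin{equation}\label{data}
\sum_{|\alpha|\le k}\|\Omega^\alpha u[0]\|_{\cH^s}<\infty .
\end{equation}
Then the solution to \eqref{nlw} is global, belongs to $L^{\frac{(d+1)(p-1)}2}(\R\times\R^d)$, and scatters in $\cH^s$ in both time directions.
\end{theorem}

The norm \eqref{data} is invariant under \eqref{scaling} and under the free flow $S(t)$, and it equals the $\cH^s$ norm on radial data. So it implies neither finite energy nor extra decay, and $s$ cannot be lowered.

\begin{definition}[Solutions and scattering]
A solution on an interval $I\ni0$ is a function with $u[\cdot]\in C(I;\cH^s)$ that lies in $L^{(d+1)(p-1)/2}(J\times\R^d)$ for compact $J\subset I$ and satisfies Duhamel's formula. It scatters forward in time if $\|u[t]-z[t]\|_{\cH^s}\to0$ as $t\to\infty$, for some free wave $z$ with data in $\cH^s$.
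\end{definition}

For global existence alone, one weighted bound on the free evolution is enough.

\begin{theorem}\label{gwp}
Let $d\ge4$ and $m=\frac{2(p+1)}{3-p}$. If $u[0]\in\cH^s$ and $z=S(t)u[0]$ satisfies
\begin{equation}\label{Z}
\int_\R\int_{\R^d}|x|^{m+1-2s}|z|^m\,dx\,dt<\infty,
\end{equation}
then the solution to \eqref{nlw} is global.
\end{theorem}

For each $l\ge0$, let $O_l$ be a Haar distributed orthogonal transformation of the spherical harmonics of degree $l$, with the $O_l$ independent. Then $O=\bigoplus_lO_l$ acts in the angular variable on functions on $\R^d$. It is an isometry of every $\cH^\sigma$, and it gains no angular regularity.

\begin{corollary}\label{random}
Let $d\ge4$. For every $(u_0,u_1)\in\cH^s$, the solution to \eqref{nlw} with data $(Ou_0,Ou_1)$ is almost surely global.
\end{corollary}

These results rest on a continuation criterion that applies to all data in $\cH^s$.

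\begin{theorem}\label{crit}
Let $d\ge3$, and let $u$ be a solution with maximal forward interval $[0,T_+)$. Suppose that
\begin{equation}\label{G}
\int_0^{T_+}\!\!\int|x|^{1-2s}|u|^{p+1}dx\,dt+\sup_{t<T_+,\ R>0}R^{2-2s}\int_{R\le|x|\le2R}|u(t)|^{p+1}dx\le B<\infty .
\end{equation}
Then $T_+=\infty$, and $u\in L^\infty+L^{\frac{(d+1)(p-1)}2}$ on $[0,\infty)\times\R^d$.
\end{theorem}

\begin{remark}
We do not prove the conjecture for all of $\cH^s$. Also, the spacetime bound in Theorem \ref{main} depends on the profile of the data. We do not claim a bound in terms of the norm alone, which \cite{D23} obtains for radial data.
\end{remark}

\subsection{Outline of earlier work}
Local well-posedness in $\cH^s$, and ill-posedness below it, are due to Lindblad and Sogge \cite{LS}. For data with finite conformal energy, scattering goes back to Strauss \cite{Strauss}. Yang \cite{Yang} and Shen \cite{ShenIO} weakened the decay that is required of the energy density. Shen \cite{ShenExt} also proved scattering outside light cones for finite energy solutions, in a range of powers.

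Below the energy space, Kenig, Ponce, and Vega \cite{KPV} used Bourgain's Fourier truncation method \cite{Bourgain} to prove global existence. The $I$-method of \cite{CKSTT} was applied to waves by Roy \cite{Roy}. These results require strictly more regularity than $s_c$.

At the critical regularity, Dodson proved scattering for radial data, first in three dimensions \cite{Dcubic,D3} and then for $d\ge4$ \cite{D23}. The proofs depend on the radial Sobolev inequality. For nonradial data in three dimensions, Dodson, Lawrie, Mendelson, and Murphy \cite{DLMM} proved scattering under the assumption that the critical norm stays bounded. Dodson also treated nonradial data in the critical Besov space based on $L^1$, for $d=3$ and $3<p\le4$; see the discussion in \cite{D23}.

Angular regularity has long been used for small data, since it enlarges the range of the Strichartz estimates; see Sterbenz \cite{Sterbenz}. Randomization in spherical harmonics appears in \cite{BL,BK}.

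\subsection{Outline of the proof}
Subtract the free wave from $u$, and apply the multiplier $r^\kappa(\partial_t+\partial_r)$ of Dafermos and Rodnianski \cite{DR}, which was used for \eqref{nlw} in \cite{Yang}. We take the scale-invariant weight $\kappa=2-2s$. When $p<3$ the error is sublinear, so \eqref{Z} gives \eqref{G} with no smallness assumption.

The bound \eqref{G} is critical on the axis $x=0$ but supercritical at every other point. The main difficulty is therefore to exclude concentration away from the axis. We do this by proving that the energy of a mollification of $u$ is almost conserved for all time. The flux of this energy bounds $V=|u|^{p-1}$ in $L^q$ on every light cone, up to a small error, where $q=\frac{p+1}{p-1}$. The argument of Stein and Tomas can be run with this cone norm in place of a spacetime norm. The resulting sum converges when $q<\frac{d+1}2$, which is exactly the condition $s>\frac12$. Together with \eqref{G}, this shows that $V$ is a small perturbation at radius $R$ for frequencies above $R^{1/2-s}$. The spacetime integral in \eqref{G} has exactly the weight needed to handle the lower frequencies.

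For scattering we return to the multiplier, with a larger $\kappa$ and a weight that decays in $t-r$. This gives a forward light cone into which only a small wave is transmitted. Small data theory applies inside the cone, and Theorem \ref{crit} controls the outside.

Section 2 contains linear estimates and small data results. Section 3 proves \eqref{G} for $d\ge4$. Section 4 proves the estimates with cone weights, and Section 5 proves Theorems \ref{gwp} and \ref{crit}. Sections 6 and 7 prove Theorem \ref{main} for $d\geq 4$ and $d=3$.

\section{Linear estimates and small solutions}
Let $f(u)=|u|^{p-1}u$, $\Box=\partial_t^2-\Delta$, $r=|x|$, and $\delta_hg(x)=g(x+h)-g(x)$. Let $\Box^{-1}G$ be the solution to $\Box\phi=G$ with $\phi[0]=0$. The $P_\nu$, $\nu\in2^{\mathbb Z}$, are radial Littlewood--Paley projections. A norm $\|\cdot\|_\rho$ is a spacetime norm. Set
\[
a=\frac2{p-1}=\frac d2-s,\qquad q=\frac{p+1}{p-1}=a+1,\qquad \rho_0=\frac{2(d+1)}{d-1},\qquad \rho_c=\frac{d+1}a .
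\]
Then $\rho_0<p+1<\rho_c$, and
\begin{equation}\label{numer}
2q=d+2-2s .
\end{equation}

For $\frac12\le\sigma\le1$, let $\|\phi\|_{Y^\sigma}=\||\nabla|^{\sigma-\frac12}\phi\|_{\rho_0}+\|\phi\|_{\frac{2(d+1)}{d-2\sigma}}$. The Strichartz estimates \cite{LS,KT} give
\begin{equation}\label{str}
\|\phi\|_{Y^\sigma}+\||\nabla|^{-1}\phi_t\|_{Y^\sigma}+\sup_t\|\phi[t]\|_{\cH^\sigma}\lesssim\|\phi[0]\|_{\cH^\sigma}+\||\nabla|^{\sigma-\frac12}\Box\phi\|_{\rho_0'} .
\end{equation}
The right side also controls $\||\nabla|^{\alpha}\phi\|_{L^{b}_tL^{n}_x}$ whenever $b>2$, $n<\infty$, $\frac1b\le\frac{d-1}2(\frac12-\frac1n)$, and $\frac1b+\frac dn-\alpha=\frac d2-\sigma$. We also use the smoothing and trace estimates (see \cite{FW})
\begin{align}
\||x|^{-\sigma-\frac12}S(t)\phi[0]\|_2&\lesssim\|\phi[0]\|_{\cH^\sigma},\qquad0<\sigma<\tfrac{d-1}2,\label{kato}\\
\sup_{r>0}\,r^{\frac d2-\sigma}\|g(r\,\cdot)\|_{L^2(S^{d-1})}&\lesssim\|g\|_{\dot H^\sigma},\qquad\quad\tfrac12<\sigma<\tfrac d2.\label{trace}
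\end{align}
The Christ--Kiselev lemma \cite{CK} says that an integral operator bounded from $L^{b_1}_t$ to $L^{b_2}_t$, $b_1<b_2$, stays bounded when its kernel is restricted to $t'<t$. Since $\rho_0'<2$, the right side of \eqref{str} with $\sigma=s$ therefore controls $\||x|^{-s-\frac12}\phi\|_2$.

The fractional chain rule gives
\begin{equation}\label{chain}
\||\nabla|^{\sigma-\frac12}f(u)\|_{\rho_0'}\lesssim\|u\|_{\rho_c}^{p-1}\|u\|_{Y^\sigma}.
\end{equation}
We recall the local theory that follows from \eqref{str} and \eqref{chain}; see \cite{LS}. Every datum in $\cH^s$ has a unique maximal solution, and it lies in $Y^s$ on compact intervals. If its $L^{\rho_c}$ norm on $[0,T_+)$ is finite, then $T_+=\infty$ and the solution scatters. Small data give global solutions with $\|u\|_{Y^s}\lesssim\|u[0]\|_{\cH^s}$. Regularity in $\cH^1$ persists.

The difference of two solutions solves $\Box\phi+Q\phi=0$ with $Q\in L^{\frac{d+1}2}$. This linear equation is well-posed in $\cH^{1/2}$. It has finite speed of propagation, and its solutions are unique in $L^{\rho_0}_{\rm loc}$.

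\begin{lemma}[Approximation]\label{approx}
Let $u$ be a solution on $I=[0,T]$. Suppose that $u^n[0]\in\cH^s\cap\cH^1$ and
\[
n^{s-\frac12}\|u^n[0]-u[0]\|_{\cH^{1/2}}+n^{s-1}\|u^n[0]\|_{\cH^1}\to0,
\]
as is the case for $u^n[0]=P_{\le n}u[0]$. Then for large $n$ the solution $u^n$ exists on $I$ and lies in $Y^1$. Moreover, $u^n-u\to0$ in $L^{\rho_c}\cap L^\infty_t\dot H^{1/2}$.
\end{lemma}
\begin{proof}
Work on an interval $[0,T']\subset I$ on which $\|u^n-u\|_{\rho_c}\le1$. Subdividing it and using \eqref{str} with $\sigma=\frac12$ and $\sigma=1$,
\[
\|f(u^n)-f(u)\|_{\rho_0'}=o(n^{\frac12-s}),\qquad\||\nabla|^{\frac12}f(u^n)\|_{\rho_0'}=o(n^{1-s}).
\]
By \eqref{str} with $\sigma=s$, both $P_{\le n}(u^n-u)$ and $P_{>n}u^n$ tend to zero in $L^{\rho_c}$. So does $P_{>n}u$. The lemma follows by continuity in $T'$.
\end{proof}

In the rest of this section $d\ge4$, so that $p<3$ and $2<q<d-1$. The exponent $m$ of Theorem \ref{gwp} satisfies $\frac1m+\frac1q=\frac12$ and $m>2p$. Let
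\[
\gamma=\frac{2s-1}m,\qquad\theta=\frac{2s-1}q,\qquad\text{so that}\qquad s-\gamma=\tfrac12+\theta .
\]

\begin{lemma}\label{angular}
We have
\begin{equation}\label{ang1}
\||x|\phi\|_m\lesssim\sum_{|\alpha|\le1}\Big(\|\Omega^\alpha\phi[0]\|_{\cH^{s-\gamma}}+\||\nabla|^\theta\Omega^\alpha\Box\phi\|_{\rho_0'}\Big).
\end{equation}
Moreover, \eqref{data} implies \eqref{Z}.
\end{lemma}
\begin{proof}
Let $\frac1n=\frac1m+\frac1{d-1}$. The embedding $W^{1,n}(S^{d-1})\subset L^m(S^{d-1})$ gives
\[
\||x|g\|_{L^m_x}^m\lesssim\sum_{|\alpha|\le1}\int_0^\infty\|\Omega^\alpha g\|_{L^n(|x|=r)}^m\,dr .
\]
Integrating in from infinity, $\|g\|_{L^n(|x|=r)}^n\lesssim\|g\|_{L^n_x}^{n-1}\|\nabla g\|_{L^n_x}$. Hence
\[
\||x|P_\nu g\|_{L^m_x}\lesssim\nu^{\frac1{d-1}}\sum_{|\alpha|\le1}\|P_\nu\Omega^\alpha g\|_{L^n_x}.
\]
The pair $(m,n)$ is admissible because $q\le\frac{d+1}2$, and $\frac d2-\frac1m-\frac dn+\frac1{d-1}=s-\gamma$. This proves \eqref{ang1} for $P_\nu\phi$. Since $|x|^m$ is an $A_m$ weight and $\rho_0'<2<m$, the Littlewood--Paley inequality gives \eqref{ang1}.

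Now let $c_\nu=\sum_{|\alpha|\le1}\|P_\nu\Omega^\alpha u[0]\|_{\cH^s}$. Then $\||x|P_\nu z\|_m\lesssim\nu^{-\gamma}c_\nu$, and the Strichartz estimate gives $\|P_\nu z\|_m\lesssim\nu^{1-\gamma}c_\nu$. Therefore
\[
\||x|^{1-\gamma}z\|_{L^m(|x|\sim R)}\lesssim\sum_\nu\min\{(\nu R)^{1-\gamma},(\nu R)^{-\gamma}\}\,c_\nu .
\]
The right side is square summable over dyadic $R$. Since $m(1-\gamma)=m+1-2s$, this proves \eqref{Z}.
\end{proof}

In high dimensions $f'$ is only H\"older continuous, and we do not try to propagate \eqref{data}. It is enough to propagate the angular derivative at the lower regularity $s-\gamma$. Let $Q_R=\{t\ge0,\ t+|x|\le R\}$. Fix a radial $\chi\in C_c^\infty(|x|<2)$ that equals one for $|x|\le1$, and let $\chi_R=\chi(\cdot/R)$.

\begin{lemma}\label{small}
Let $w$ be a free wave, or a solution to \eqref{nlw} with $\|w[0]\|_{\cH^s}$ sufficiently small. If $w[0],\Omega w[0]\in\cH^s$, then
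\[
\iint_{Q_R}|x|^m|w|^m\,dx\,dt=o(R^{2s-1})\qquad\text{as }R\to\infty .
\]
This is uniform when $(w[0],\Omega w[0])$ ranges over a compact set.
\end{lemma}
\begin{proof}
We treat the nonlinear case, since the free case is easier. Let $\rho_1=\frac{d+1}{2+\theta}$. Then
\begin{equation}\label{holder}
\||\nabla|^\theta f'(w)\|_{\rho_1}\lesssim\|w\|_{\rho_c}^{p-1-\frac2q}\,\||\nabla|^{s-\frac12}w\|_{\rho_0}^{\frac2q}.
\end{equation}
For $p>2$ this is the usual fractional chain rule followed by interpolation. For $p<2$ it is the chain rule for H\"older continuous functions \cite[Proposition A.1]{Visan}, which applies because $\theta/(s-\frac12)=\frac2q<p-1$ and $\rho_c/(p-1)>1$. The value $p=2$ does not occur in our range.

Let $w_1,w_2$ be small solutions. Their difference solves $\Box\phi+Q\phi=0$, where $Q=\int_0^1f'(w_2+\tau(w_1-w_2))\,d\tau$. By the fractional product rule,
\[
\||\nabla|^\theta(Q\phi)\|_{\rho_0'}\lesssim\big(\|Q\|_{\frac{d+1}2}+\||\nabla|^\theta Q\|_{\rho_1}\big)\|\phi\|_{Y^{s-\gamma}} .
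\]
The first factor is small by \eqref{holder}. So the linear equation can be solved in $Y^{s-\gamma}$, and by uniqueness
\[
\||\nabla|^\theta(f(w_1)-f(w_2))\|_{\rho_0'}\lesssim\|w_1[0]-w_2[0]\|_{\cH^{s-\gamma}} .
\]
Apply this with $w_2=0$, and then with $w_2$ a rotation of $w_1$ through an angle tending to zero. By \eqref{ang1},
\[
\||x|w_1\|_m\lesssim\sum_{|\alpha|\le1}\|\Omega^\alpha w_1[0]\|_{\cH^{s-\gamma}}.
\]

Take $w_1[0]=\chi_Rw[0]$, so that $w_1=w$ on $Q_R$. By scaling, multiplication by $R^{-\gamma}\chi_R$ is bounded from $\cH^s$ to $\cH^{s-\gamma}$ uniformly in $R$. It tends to zero on $C_c^\infty$, hence uniformly on compact sets. Since $m\gamma=2s-1$, the lemma follows.
\end{proof}

\section{Weighted Morawetz estimates}
Let $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$. Let $\ang=r^{-1}\nabla_\omega$ be the angular gradient, and put
\[
\cL v=Lv+\frac{d-1}{2r}v,\qquad e(v)=(\cL v)^2+|\ang v|^2+\frac{v^2}{r^2}+|v|^{p+1}.
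\]
Suppose that $\Box v+f(v)=G$. Let $\psi=r^{\frac{d-1}2}v$, $c_d=\frac{(d-1)(d-3)}4$, and $\beta=\frac{(d-1)(p-1)}2>2$. Then
\begin{equation}\label{psi}
\underline LL\psi-r^{-2}\Delta_\omega\psi+c_dr^{-2}\psi+r^{-\beta}f(\psi)=r^{\frac{d-1}2}G .
\end{equation}
Multiply by $r^\kappa L\psi$. Up to a divergence on the sphere,
\begin{equation}\label{ident}
\begin{aligned}
&\underline L\Big(\frac{r^\kappa}2(L\psi)^2\Big)+L\Big(\frac{r^{\kappa-2}}2(|\nabla_\omega\psi|^2+c_d\psi^2)+\frac{r^{\kappa-\beta}}{p+1}|\psi|^{p+1}\Big)+\frac\kappa2r^{\kappa-1}(L\psi)^2\\
&\qquad+\frac{2-\kappa}2r^{\kappa-3}(|\nabla_\omega\psi|^2+c_d\psi^2)+\frac{\beta-\kappa}{p+1}r^{\kappa-\beta-1}|\psi|^{p+1}=r^{\kappa+d-1}G\,\cL v .
\end{aligned}
\end{equation}

\begin{lemma}\label{mult}
Let $d\ge4$, $0<\kappa<2$, $0<D\le\infty$, and $h=e^{-(t-r)/D}$. Let $v$ be a finite linear combination of free waves and solutions to \eqref{nlw} on $[0,T]$, each with data in $\cH^s\cap\cH^1$. Suppose that $v[0]=0$, and let $G=\Box v+f(v)$. Then, with all integrals restricted to $Q_R\cap\{t\le T\}$,
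\begin{equation}\label{multest}
\sup_t\int hr^\kappa|v|^{p+1}dx+\iint h\Big(r^{\kappa-1}e(v)+\frac{r^\kappa}D(\cL v)^2\Big)\lesssim\iint\frac{h\,r^{\kappa+1}}{1+r/D}\,G^2 .
\end{equation}
The constant does not depend on $D$, $R$, or $T$.
\end{lemma}
\begin{proof}
Suppose first that $v$ is $C^2$. Multiply \eqref{ident} by $h$ and integrate in $dr\,d\omega\,dt$, using $Lh=0$ and $\underline Lh=-2h/D$. The boundary terms on the axis vanish, and the flux through $t+r=R$ is nonnegative. Since $c_d>0$, the left side of \eqref{multest} is at most $C\iint hr^\kappa|G||\cL v|$. Now use the Cauchy--Schwarz inequality.

In general, let $v_\delta$ be a spatial mollification of $v$ at scale $\delta$. Its source is $G_\delta+f(v_\delta)-f(v)_\delta$. By \eqref{str} with $\sigma=1$ and Hardy's inequality,
\[
\|\cL v_\delta\|_{\rho_0}\lesssim\delta^{-\frac12},\qquad\|f(v_\delta)-f(v)_\delta\|_{\rho_0'}\lesssim\|v\|_{\rho_c}^{p-1}\sup_{|y|\le\delta}\|\delta_yv\|_{\rho_0}=o(\delta^{\frac12}).
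\]
So the commutator contributes $o(1)$. Since $r^{\kappa+1}$ is an $A_2$ weight, $G_\delta\to G$ in the weighted norm on any smaller cone, provided the right side of \eqref{multest} is finite. Let $\delta\to0$ and use Fatou's lemma.
\end{proof}

\begin{proposition}\label{apriori}
Under the hypotheses of Theorem \ref{gwp}, the solution satisfies \eqref{G}.
\end{proposition}
\begin{proof}
We first show that $z$ satisfies \eqref{G}. Let $d\mu=r^{-d-1}dx\,dt$. By \eqref{kato} and \eqref{Z}, $r^az\in L^2(\mu)\cap L^m(\mu)$. Hence $r^az\in L^{p+1}(\mu)$, which is the spacetime bound in \eqref{G}.

For the fixed time bound, scaling reduces matters to $R=1$. Let $z_\tau(t)$ be the average of $z$ over $[t,t+\tau]$. Then
\[
\|z(t)-z_\tau(t)\|_{L^2_x}\lesssim\tau^s,\qquad\|z_\tau(t)\|_{L^m(1\le|x|\le2)}\lesssim\tau^{-\frac1m}.
\]
Optimizing in $\tau$, for $\alpha\ge1$,
\[
\big|\{1\le|x|\le2:|z(t)|>\alpha\}\big|\lesssim\inf_\tau\big(\tau^{2s}\alpha^{-2}+\tau^{-1}\alpha^{-m}\big)\lesssim\alpha^{-1-\frac m2}.
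\]
This suffices because $m>2p$.

Now suppose that $u[0]\in\cH^1$ as well, and let $v=u-z$. Then $|G|\lesssim(|v|^{p-1}+|z|^{p-1})|z|$. Let $\cE$ be the left side of \eqref{multest} with $\kappa=2-2s$ and $D=\infty$. By H\"older's inequality,
\begin{equation}\label{sublinear}
\cE\lesssim\Big(\iint r^{1-2s}(|v|^{p+1}+|z|^{p+1})\Big)^{\frac2q}\Big(\iint r^{m+1-2s}|z|^m\Big)^{\frac2m}.
\end{equation}
The right side is finite, since $r^av\in L^2(\mu)\cap L^{\rho_c}(\mu)$ on compact time intervals. Because $q>2$, \eqref{sublinear} bounds $\cE$ in terms of $\|u[0]\|_{\cH^s}$ and \eqref{Z} only. Let $R\to\infty$.

For general data, apply this to $P_{\le n}u[0]$, which satisfies \eqref{Z} uniformly because $r^{m+1-2s}$ is an $A_m$ weight. Then use Lemma \ref{approx} and Fatou's lemma, and let $T\to T_+$.
\end{proof}

\section{Estimates for potentials with bounded flux}
In this section $d\ge3$, $I=[0,T]$, and $0<\eps<1$. No constant depends on $T$ or $\eps$. Let $\cV$ be the set of functions $V\ge0$, supported in $I\times\R^d$, with the following three properties.
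\begin{itemize}
\item[(V1)] $V\le V_1+V_2$, where $V_1,V_2\ge0$ and
\[
\sup_{t_0,x_0,\pm}\int V_1(t_0\pm|x-x_0|,x)^q\,dx\le\eps,\qquad\|V_2\|_q+\|V_2\|_{\frac{d+1}2}\le\eps^{\frac1q}.
\]
\item[(V2)] $\int_{R\le|x|\le2R}V(t)^q\,dx\le R^{2s-2}$ for all $t$ and all $R\ge8$.
\item[(V3)] $\iint\langle x\rangle^{1-2s}V^q\,dx\,dt\le1$.
\end{itemize}
Define
\[
\|g\|_X=\sup_{V\in\cV}\|V^{\frac12}g\|_2 .
\]
The set $\cV$ is convex. So an estimate with one weight on both sides of an operator implies the same estimate with two different weights.

Let $\cT$ denote any operator of the form
\[
\cT g(t)=\int_0^te^{\pm i(t-t')|\nabla|}b(-i\nabla)g(t')\,dt',\qquad|\partial^\alpha b(\xi)|\lesssim_\alpha|\xi|^{-1-|\alpha|}.
\]
By stationary phase, the convolution kernel $K_\nu$ of $P_\nu\cT$ satisfies
\begin{equation}\label{kernel}
|K_\nu(t,x)|\lesssim\nu^{d-1}\langle\nu|(t,x)|\rangle^{-\frac{d-1}2}\langle\nu(|t|-|x|)\rangle^{-2}.
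\end{equation}
Use smooth cutoffs to write $K_\nu=\sum_{\ell\ge1}K_{\nu,\ell}$, with $\ell$ dyadic. Here $K_{\nu,\ell}$ is supported where $\nu|(t,x)|\le2\ell$ and $\langle\nu|(t,x)|\rangle\sim\ell$. We use the same symbol for a kernel and its operator.

The next lemma adapts the proof of the Stein--Tomas theorem \cite{Tomas}. For estimates with weights in Morrey spaces, see \cite{RV}.

\begin{lemma}\label{ST}
For any $V\ge0$,
\begin{equation}\label{ST1}
\|V^{\frac12}K_{\nu,\ell}V^{\frac12}\|_{2\to2}^q\lesssim\nu^{2s-2}\,\ell^{\frac12-s}\,\Theta,
\end{equation}
where
\[
\Theta=\sup_{t_0,x_0}\ \nu\iint_{|t-t_0|\le2\ell/\nu}\langle\nu(|t-t_0|-|x-x_0|)\rangle^{-2}\,V(t,x)^q\,dx\,dt .
\]
\end{lemma}
\begin{proof}
Consider the analytic family $V^{q\zeta/2}K_{\nu,\ell}V^{q\zeta/2}$. At each fixed time, convolution with $K_{\nu,\ell}$ has norm $O(\nu^{-1})$ on $L^2_x$. So when $\operatorname{Re}\zeta=0$ the norm is $O(\ell\nu^{-2})$. When $\operatorname{Re}\zeta=1$, Schur's test and \eqref{kernel} bound the norm by $C\nu^{d-2}\ell^{-\frac{d-1}2}\Theta$. Stein's interpolation theorem at $\zeta=\frac1q$ bounds the left side of \eqref{ST1} by $C\nu^{d-2q}\ell^{q-\frac{d+1}2}\Theta$. Now use \eqref{numer}.
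\end{proof}

For $V\in\cV$ we have two bounds on $\Theta$:
\begin{equation}\label{theta}
\Theta\lesssim\eps\max\{1,\nu\},\qquad\Theta\lesssim\ell\,\sup_t\int V(t)^q\,dx .
\end{equation}
To get the first, foliate by time translates of the cone. The term $V_1$ contributes $O(\eps)$, and $V_2$ contributes $O(\eps\nu)$. Since $s>\frac12$, we may sum \eqref{ST1} in $\ell$ to get
\begin{equation}\label{single}
\|V^{\frac12}P_\nu\cT V^{\frac12}\|_{2\to2}\lesssim\Lambda_\nu:=\big(\eps\nu^{2s-2}\max\{1,\nu\}\big)^{\frac1q}.
\end{equation}
The same proof works without the restriction $t'<t$. So a $TT^*$ argument gives
\begin{equation}\label{singlefree}
\|P_\nu e^{\pm it|\nabla|}\phi\|_X\lesssim\Lambda_\nu^{\frac12}\|P_\nu\phi\|_{\dot H^{1/2}} .
\end{equation}

\begin{lemma}\label{high}
For $V\in\cV$,
\begin{gather}
\|P_{>1}e^{\pm it|\nabla|}\phi\|_X\lesssim\eps^{\frac1{2q}}\|\phi\|_{\dot H^{1/2}},\qquad\|P_{>1}\cT(V^{\frac12}g)\|_X\lesssim\eps^{\frac1q}\|g\|_2,\label{high1}\\
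\|P_\nu\cT(V^{\frac12}g)\|_{\rho_0}+\nu^{\frac12-s}\|P_\nu\cT(V^{\frac12}g)\|_{\rho_c}\lesssim\max\{1,\nu^{-\frac{1-s}q}\}\|g\|_2 .\label{high2}
\end{gather}
\end{lemma}
\begin{proof}
For the weight $V_1$, the factor $\max\{1,\nu\}$ is absent from \eqref{single} and \eqref{singlefree}, so we can sum over $\nu>1$. For the weight $V_2$, use \eqref{str} with $\sigma=\frac12$, together with $\|V_2^{1/2}\|_{d+1}\le\eps^{1/2q}$. The two mixed terms in the second estimate of \eqref{high1} follow from the homogeneous estimates and the Christ--Kiselev lemma, since $\rho_0'<2<\rho_0$. For \eqref{high2}, combine \eqref{str} with the dual of \eqref{singlefree} when $\nu\le1$, and with the dual of the first estimate in \eqref{high1} when $\nu>1$. Then use the Christ--Kiselev lemma again.
\end{proof}

Far from the axis, (V2) lets us go to much lower frequencies. For $j\ge0$ let
\[
R_j=2^{j+10}\eps^{-1},\qquad\nu_j=\eps\,2^{-j(s-\frac12)}.
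\]
Note that
\begin{equation}\label{nuj}
\nu_jR_j\ge2^{10},\qquad\nu_j^2\sim\eps^{3-2s}R_j^{1-2s}.
\end{equation}
Let $A_0=I\times\{|x|\le R_0\}$ and $A_j=I\times\{R_{j-1}<|x|\le R_j\}$. Let $A_j^*$ be the spatial $R_j/4$ neighborhood of $A_j$. The sets $A_j^*$ have bounded overlap. Fix a radial $\eta\in C_c^\infty(|x|<1)$ with $\eta\ge0$ and $\int\eta=1$. Let $\eta_j=\nu_j^d\eta(\nu_j\cdot)$, and define the high-pass filter
\[
\Pi g=\sum_{j\ge0}1_{A_j}(g-\eta_j*g).
\]
Finally, let $\|\cdot\|_\sharp=\|\cdot\|_{\cH^0}+\|\cdot\|_{\cH^{1/2}}$.

\begin{proposition}\label{key}
Let $c=(s-\frac12)/q$. For $V\in\cV$,
\[
\|\Pi\cT(V^{\frac12}g)\|_X\lesssim\eps^c\|g\|_2,\qquad\|\Pi S(t)\phi[0]\|_X\lesssim\|\phi[0]\|_\sharp .
\]
\end{proposition}
\begin{proof}
On $A_j$, write $\Pi=P_{>1}+\sum_\nu b_{j,\nu}P_\nu$. The multiplier $b_{j,\nu}$ has symbol $1-\hat\eta(\xi/\nu_j)$ if $\nu\le1$, and $-\hat\eta(\xi/\nu_j)$ if $\nu>1$. On $|\xi|\sim\nu$ these are symbols of size $\min\{1,(\nu/\nu_j)^2\}$ and $(\nu_j/\nu)^2$, respectively. The operator $P_{>1}$ is handled by \eqref{high1}. The terms with $\nu>1$ can be summed in both $j$ and $\nu$ by \eqref{single}.

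Let $\nu\le1$. If $2\ell/\nu\le R_j/4$, then $1_{A_j}K_{\nu,\ell}$ only sees $A_j^*$, so we may replace $V$ by $V1_{A_j^*}$. For $j\ge1$, \eqref{theta} and (V2) give $\Theta\lesssim\min\{\eps,\ell R_j^{2s-2}\}$. By \eqref{ST1}, these values of $\ell$ contribute at most
\[
C\big(\nu^{2s-2}\eps^{\frac32-s}R_j^{(2s-2)(s-\frac12)}\big)^{\frac1q}\|g\|_{L^2(A_j^*)}\lesssim\eps^c\Big(\frac{\nu_j}\nu\Big)^{\frac{2-2s}q}\|g\|_{L^2(A_j^*)} .
\]
For $j=0$, the bound on the right follows from $\Theta\lesssim\eps$ alone.

The remaining $\ell$ satisfy $\ell\gtrsim\nu R_j$. Using $\Theta\lesssim\eps$, they contribute at most
\[
C\big(\nu^{2s-2}(\nu R_j)^{\frac12-s}\eps\big)^{\frac1q}\|g\|_2\lesssim\eps^{2c}\Big(\frac{\nu_j}\nu\Big)^{\frac{3-2s}{2q}}2^{-jc(s-\frac12)}\|g\|_2 .
\]
In both bounds the power of $\nu_j/\nu$ lies in $(0,1)$. Multiply by $\min\{1,(\nu/\nu_j)^2\}$, sum in $\nu$, and square sum in $j$. This proves the first estimate.

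For the second, note that $\frac12>\frac{1-s}q$. So \eqref{singlefree} and \eqref{high1} give $\|S(t)\phi[0]\|_X\lesssim\|\phi[0]\|_\sharp$. They also give
\[
\|\eta_j*S(t)\phi[0]\|_X\lesssim\sum_\nu\langle\nu/\nu_j\rangle^{-2}(\nu\Lambda_\nu)^{\frac12}\|\phi[0]\|_{\cH^0}\lesssim\nu_j^{\frac12-\frac{1-s}q}\|\phi[0]\|_{\cH^0},
\]
which is summable in $j$.
\end{proof}

\section{Global well-posedness}
\begin{proof}[Proof of Theorem \ref{crit}]
Constants in this proof may depend on $B$, and $\eps$ will be small depending on $B$. Let
\[
U=\eta*u,\qquad W=u-U=-\int\eta(y)\,\delta_{-y}u\,dy .
\]
The bound \eqref{G} is invariant under \eqref{scaling}. Also, $\dot H^{d/2q}\subset L^{p+1}$ and $\frac d{2q}>s$. So by dominated convergence, after rescaling with $\lambda$ small we may assume that
\begin{equation}\label{norm0}
\|P_{\le1}u[0]\|_{\cH^1}+\|P_{>1}u[0]\|_{\cH^s}+\|U(0)\|_{L^{p+1}_x}\le\eps .
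\end{equation}
By Plancherel's theorem,
\begin{equation}\label{datadiff}
\sum_{\nu\ge1}\nu^{2s-1}\sup_{|h|\le1/\nu}\|\delta_hu[0]\|_\sharp^2\lesssim\eps^2 .
\end{equation}

For $T<T_+$, let
\[
\mathcal R(T)=\int_0^T\!\!\int|U_t|\,|\eta*f(u)-f(U)|\,dx\,dt,\qquad\mathcal N(T)=\mathcal R(T)+\|W\|^2_{L^{\rho_0}\cap L^{\rho_c}([0,T]\times\R^d)} .
\]
Since $u\in Y^s$ on compact intervals, $\mathcal N$ is finite and continuous, and $\mathcal N(0)=0$. We will show that
\begin{equation}\label{boot}
\mathcal N(T)\le\eps\qquad\Longrightarrow\qquad\mathcal N(T)\lesssim\eps^{3-2s}.
\end{equation}
Assume the left side of \eqref{boot}, and let $I=[0,T]$.\medskip

\noindent\emph{The potentials.} The function $U$ is $C^2$, has finite energy, and solves $\Box U+f(U)=f(U)-\eta*f(u)$. Let $\varphi:\R^d\to I$ be $1$-Lipschitz. Integrating the energy identity over $\{0\le t\le\varphi(x)\}$ gives
\begin{equation}\label{flux}
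\int|U(\varphi(x),x)|^{p+1}dx\lesssim\eps^2+\mathcal R(T)\lesssim\eps .
\end{equation}
This applies to the part of any light cone that lies in $I\times\R^d$. Since $\rho_0<p+1<\rho_c$, the $L^q$ and $L^{\frac{d+1}2}$ norms of $|W|^{p-1}$ are at most $\eps^{\frac{p-1}2}\le\eps^{\frac1q}$. Properties (V2) and (V3) follow from \eqref{G}. Thus $|U|^{p-1}$, and $|u(\cdot+h)|^{p-1}$ for $|h|\le1$, all belong to $C\cV$. In particular, for $|h|\le1$,
\begin{equation}\label{source}
\delta_hf(u)=V^{\frac12}g,\qquad\text{with }V\in\cV\text{ and }\|g\|_2\lesssim\|\delta_hu\|_X .
\end{equation}
The last norm is finite, because $\delta_hu\in L^{\rho_0}\cap L^{\rho_c}$, and $\cV$ is bounded in $L^q$ for fixed $T$.\medskip

\noindent\emph{Spatial differences.} By Duhamel's formula, \eqref{source}, and Proposition \ref{key},
\[
\|\Pi\delta_hu\|_X\lesssim\|\delta_hu[0]\|_\sharp+\eps^c\|\delta_hu\|_X .
\]
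For the low frequencies, use $\|\delta_h\eta_j*u\|_{L^{p+1}(A_j)}\lesssim|h|\nu_j\|u\|_{L^{p+1}(A_j^*)}$. By H\"older's inequality, \eqref{nuj}, (V3), and \eqref{G}, every $V\in\cV$ satisfies
\begin{equation}\label{low}
\sum_j\iint_{A_j}V|\delta_h\eta_j*u|^2\lesssim|h|^2\sum_j\nu_j^2\iint_{A_j^*}(V^q+|u|^{p+1})\lesssim|h|^2\eps^{3-2s}.
\end{equation}
Therefore, for $\eps$ small and $|h|\le1$,
\begin{equation}\label{diff}
\|\delta_hu\|_X\lesssim\|\delta_hu[0]\|_\sharp+|h|\,\eps^{\frac32-s}\lesssim\eps^{\frac32-s}.
\end{equation}

\noindent\emph{The time derivative.} We claim that
\begin{equation}\label{time}
\|U_t\|_X\lesssim\eps^{\frac32-s}.
\end{equation}
The free part of $U_t$ has data of $\sharp$ norm $O(\eps)$. For the Duhamel part, write
\[
\eta*f(u)=\sum_k\Delta^{-1}\partial_k\int\partial_k\eta(y)\,\delta_{-y}f(u)\,dy .
\]
So this part is an average of terms $\cT\delta_{-y}f(u)$. By \eqref{source}, \eqref{diff}, and Proposition \ref{key}, $\|\Pi U_t\|_X\lesssim\eps^{3/2-s}$.

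It remains to estimate $\partial_tg$ on $A_j$, where $g=\eta_j*U$. For $(t,x)\in A_j$, let $J=I\cap[t-\nu_j^{-1},t]$ and
\[
M_j(t,x)^{p+1}=\nu_j^{d+1}\int_J\int_{|y-x|\le2/\nu_j}|u|^{p+1}dy\,dt' .
\]
For $j\ge1$, \eqref{G} gives $M_j^{p+1}\lesssim\nu_j^dR_j^{2s-2}$. For $j=0$, \eqref{flux} and the bound on $W$ give $M_0^{p+1}\lesssim\nu_0^d\eps$. In both cases $M_j^{p+1}\lesssim\nu_j^{2q}$, that is, $M_j^{p-1}\lesssim\nu_j^2$.

Now $g_{tt}=\Delta g-\eta_j*\eta*f(u)$, so
\[
\nu_j^2\int_J|g(t',x)|\,dt'+\int_J|g_{tt}(t',x)|\,dt'\lesssim\nu_jM_j+\nu_j^{-1}M_j^p\lesssim\nu_jM_j .
\]
If $t\ge\nu_j^{-1}$, the left side controls $|g_t(t,x)|$. If $t<\nu_j^{-1}$, it controls $|g_t(t,x)-g_t(0,x)|$. Hence
\[
|g_t(t,x)|\lesssim\nu_jM_j(t,x)+1_{t<1/\nu_j}|g_t(0,x)| .
\]
Since $\|M_j\|_{L^{p+1}(A_j)}\lesssim\|u\|_{L^{p+1}(A_j^*)}$, the first term is estimated exactly as in \eqref{low}. For the second, Bernstein's inequality gives $\|g_t(0)\|_{L^{p+1}_x}\lesssim\nu_j^{d/2q}\eps$. By (V3), its total contribution to $\sum_j\iint_{A_j}V|g_t|^2$ is at most
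\[
C\eps^2\sum_jR_j^{\frac{2s-1}q}\nu_j^{\frac{d+1}q-1}=C\eps^2\sum_j\nu_j(\nu_jR_j)^{\frac{2s-1}q}\lesssim\eps^3 .
\]
The sum converges because $3-2s<q$. This proves \eqref{time}.\medskip

\noindent\emph{Closing the bootstrap.} We have the pointwise bound
\[
|\eta*f(u)-f(U)|\lesssim\int\eta(y)\big(|u(\cdot-y)|^{p-1}+|U|^{p-1}\big)\big(|\delta_{-y}u|+|W|\big)\,dy .
\]
So by \eqref{diff} and \eqref{time},
\[
\mathcal R(T)\lesssim\|U_t\|_X\sup_{|h|\le1}\|\delta_hu\|_X\lesssim\eps^{3-2s}.
\]

To estimate $W$, fix $\nu$ and let $h_k=\min\{1,\nu^{-1}\}e_k$ for $1\le k\le d$. On the Fourier support of $P_\nu$ we have $\sum_k|e^{ih_k\cdot\xi}-1|^2\sim\min\{1,\nu\}^2$. Hence $P_\nu W=\sum_kb_kP_\nu\delta_{h_k}u$, with multipliers $b_k$ of size $\min\{1,\nu\}$. Apply Duhamel's formula to $\delta_{h_k}u$, and use \eqref{str}, \eqref{high2}, \eqref{source}, and \eqref{diff}. This gives
\[
\|P_\nu W\|_{L^{\rho_0}\cap L^{\rho_c}}\lesssim
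\begin{cases}
\nu^{1-\frac{1-s}q}\eps^{\frac32-s},&\nu\le1,\\[2pt]
\nu^{s-\frac12}\sup_{|h|\le1/\nu}\|\delta_hu[0]\|_\sharp+\nu^{s-\frac32}\eps^{\frac32-s},&\nu>1.
\end{cases}
\]
By \eqref{datadiff} and the Littlewood--Paley inequality, $\|W\|^2_{L^{\rho_0}\cap L^{\rho_c}}\lesssim\eps^{3-2s}$. This proves \eqref{boot}.

Since $3-2s>1$, we conclude that $\mathcal N(T)\le\eps$ for all $T<T_+$, if $\eps$ is small. So $W\in L^{\rho_c}([0,T_+)\times\R^d)$, and $U\in L^\infty_tL^{p+1}_x$ by \eqref{flux}. By \eqref{G} and H\"older's inequality, the integral of $|u(t)|$ over unit balls is uniformly bounded, so $U\in L^\infty$. If $T_+$ were finite, $u$ would lie in $L^{\rho_c}([0,T_+)\times\R^d)$, which is impossible.
\end{proof}

Theorem \ref{gwp} follows from Proposition \ref{apriori}, Theorem \ref{crit}, and time reversal.

\begin{proof}[Proof of Corollary \ref{random}]
Let $g=\sum_lg_l\in L^2(S^{d-1})$ be expanded in spherical harmonics, and fix $\omega\in S^{d-1}$. Let $N_l$ be the dimension of the space of harmonics of degree $l$. Evaluation at $\omega$ is a functional of norm $CN_l^{1/2}$ on this space, and $O_lg_l$ is uniformly distributed on a sphere in it. Hence $\mathbb E|O_lg_l(\omega)|^m\lesssim\|g_l\|_{L^2}^m$. These random variables are independent and symmetric, so Khinchin's inequality gives $\mathbb E|Og(\omega)|^m\lesssim\|g\|_{L^2}^m$.

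The operator $O$ commutes with $S(t)$, and $a(m-2)=m+2$. So for $z=S(t)(u_0,u_1)$,
\[
\mathbb E\iint r^{m+1-2s}|Oz|^m\lesssim\Big(\sup_{t,r}\,r^a\|z(t,r\,\cdot)\|_{L^2(S^{d-1})}\Big)^{m-2}\iint r^{-2s-1}z^2 .
\]
This is finite by \eqref{kato} and \eqref{trace}. Thus \eqref{Z} holds almost surely.
\end{proof}

\section{Scattering when $d\ge4$}
Assume \eqref{data}. By Lemma \ref{angular}, Proposition \ref{apriori}, and Theorem \ref{crit}, the solution is global and
\begin{equation}\label{sum}
u\in L^\infty+L^{\rho_c}\qquad\text{on }[0,\infty)\times\R^d .
\end{equation}
By time reversal, it suffices to show that $u\in L^{\rho_c}([0,\infty)\times\R^d)$.

Let $\epsilon_0>0$ be small. Choose $R_*$ so large that $\|(1-\chi_{R_*})u[0]\|_{\cH^s}\le\epsilon_0$. Let $w$ be the solution to \eqref{nlw} with these data, and put
\[
z=S(t)(\chi_{R_*}u[0]),\qquad v=u-w-z .
\]
Then $v[0]=0$ and $\Box v=-N$, where $N=f(u)-f(w)$.

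\begin{proposition}\label{shell}
Let $1\le\kappa<3-2s$. As $D\to\infty$,
\begin{equation}\label{shell1}
\iint_{t\ge0}e^{-\frac{t-r}D}\Big(r^{\kappa-1}e(v)+\frac{r^\kappa}D(\cL v)^2\Big)\,dx\,dt=o(D^{\kappa+2s-2}).
\end{equation}
\end{proposition}
\begin{proof}
Replace $u[0]$ by $P_{\le n}u[0]$ in the definitions of $u,w,z,v$. These data and their angular derivatives form a precompact set, so Lemma \ref{small} holds uniformly for large $n$. By Lemma \ref{approx} and weak lower semicontinuity, it suffices to prove \eqref{shell1} for the approximations on bounded cones, with uniform bounds.

Let $\zeta=|w|+|z|$ and $G=\Box v+f(v)$. Then $|G|\lesssim(|v|^{p-1}+\zeta^{p-1})\zeta$. By finite speed of propagation, $v$ and $G$ vanish for $r>t+2R_*$. Take $D\ge2R_*$, and restrict all integrals to $t-r\ge-D$. Let $\cE$ be the spacetime integral on the left of \eqref{multest}. By Lemma \ref{mult} and H\"older's inequality, $\cE$ is finite and
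\[
\cE\lesssim\cE^{\frac2q}\Big(\iint\frac{h\,r^{\kappa-1}(r\zeta)^m}{(1+r/D)^{m/2}}\Big)^{\frac2m}+\iint\frac{h\,r^{\kappa+1}\zeta^{2p}}{1+r/D}.
\]
By Young's inequality, $r^2\zeta^{2p}\lesssim\zeta^{p+1}+(r\zeta)^m$. Since $\frac2q+\frac2m=1$, we get
\[
\cE\lesssim\iint\frac{h\,r^{\kappa-1}}{1+r/D}\big((r\zeta)^m+\zeta^{p+1}\big).
\]
By Lemma \ref{small}, $\iint_{Q_R}(r\zeta)^m=o(R^{2s-1})$. Also $\iint_{Q_R}\zeta^{p+1}=o(R^{2s-1})$, by H\"older's inequality and the density of bounded, compactly supported functions in $L^{\rho_c}$. This is uniform in $n$: the proof of Lemma \ref{approx} works on $[0,\infty)$ for small solutions, so the approximations of $\zeta$ converge in $L^{\rho_c}$.

The weight $hr^{\kappa-1}(1+r/D)^{-1}$ is $O(DR^{\kappa-2})$ on $Q_R\setminus Q_{R/2}$ when $R\ge D$, and it is $O(D^{\kappa-1})$ on $Q_D$. Therefore
\[
\cE\lesssim D\sum_{R=2^kD,\ k\ge0}o(R^{\kappa+2s-3})=o(D^{\kappa+2s-2}).\qedhere
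\]
\end{proof}

This controls the outside of every forward light cone. Indeed, for any $\tau$, \eqref{shell1} with $\kappa=1$ gives $v\in L^{p+1}(\{t-r\le\tau\})$. By \eqref{sum}, $|v|$ is at most a constant plus an $L^{\rho_c}$ function. Since $p+1<\rho_c$,
\begin{equation}\label{outside}
u\in L^{\rho_c}(\{t\ge0,\ t-r\le\tau\})\qquad\text{for every }\tau .
\end{equation}

Now we turn to the inside. Let $\Gamma_\tau=\{t-r>\tau\}$. Its boundary $C_\tau$ is parametrized by $x$ and carries the measure $dx$.

\begin{proposition}\label{inside}
There exist $\tau$, as large as we wish, and a free wave $y$ with $\|y[0]\|_{\cH^s}\le\epsilon_0$, such that
\[
v=y-\Box^{-1}(1_{\Gamma_\tau}N)\qquad\text{on }\Gamma_\tau .
\]
\end{proposition}
\begin{proof}
Fix $\kappa=2-s\in(1,3-2s)$, and let
\[
\Phi(\tau)=\int_{C_\tau}e(v)\,dx,\qquad\Psi(\tau)=\int_{C_\tau}r^\kappa(\cL v)^2dx .
\]
Apply Proposition \ref{shell} with the exponents $1$ and $\kappa$. On a set of $\tau\in[D,2D]$ of positive measure,
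\begin{equation}\label{goodcone}
D^{2-2s}\Phi(\tau)+D^{2-2s-\kappa}\Psi(\tau)=o(1)\qquad\text{as }D\to\infty .
\end{equation}
For almost every $\tau$, the tangential derivatives of $v|_{C_\tau}$ are the restrictions of those of $v$, and $\tau$ is a Lebesgue point of the $L^2$-valued function $\tau\mapsto\cL v|_{C_\tau}$. Choose such a $\tau$ satisfying \eqref{goodcone}, and write $\Gamma=\Gamma_\tau$, $C=C_\tau$.

For $g\in C_c^\infty(\Gamma)$, let $\phi_g$ be the advanced solution to $\Box\phi=g$ minus the retarded one. This is a smooth free wave. Near $C$ it equals the advanced solution, so its restriction to $C$ has compact support. For a cutoff $\vartheta=\vartheta(t-r)$ we have $\Box(\vartheta v)=-\vartheta N+2\vartheta'\cL v$. Test this against the advanced solution, and let $\vartheta$ tend to $1_\Gamma$. We obtain
\begin{equation}\label{green}
\iint\big(v+\Box^{-1}(1_\Gamma N)\big)g\,dx\,dt=2\int_C\cL v\ \phi_g\,dx .
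\end{equation}

Let $\phi$ be any smooth free wave whose restriction to $C$ has compact support. Write $2\partial_t=L+\underline L$, integrate by parts along $L$, and use the linear version of \eqref{psi}. This gives
\begin{equation}\label{B}
2\int_C\cL v\ \partial_t\phi\,dx=\mathcal B(\phi):=\int_C\Big(\cL v\,\cL\phi+\ang v\cdot\ang\phi+c_d\frac{v\phi}{r^2}\Big)dx .
\end{equation}
By the flux identity and Hardy's inequality, $|\mathcal B(\phi)|\lesssim\Phi^{1/2}\|\phi[0]\|_{\cH^1}$.

Let $\varrho(t)=D^{-1}\varrho_1(t/D)$, where $\varrho_1$ is a smooth probability density supported in $[0,1]$. Let $k(t)=1_{t>0}\int_t^\infty\varrho$. With convolutions taken in time,
\[
\phi_g=\varrho*\phi_g+\partial_t(k*\phi_g).
\]
Since $k*g$ is again supported in $\Gamma$, \eqref{B} applies to $k*\phi_g=\phi_{k*g}$. Also, $|\hat k(\xi)|\lesssim\min\{D,|\xi|^{-1}\}\le D^{1-s}|\xi|^{-s}$. Hence
\begin{equation}\label{hi}
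|\mathcal B(k*\phi_g)|\lesssim D^{1-s}\Phi^{\frac12}\|\phi_g[0]\|_{\cH^{1-s}} .
\end{equation}
Next, for any free wave $\phi$, the inequality $\sup_t|\phi|^2\le2\|\phi\|_{L^2_t}\|\phi_t\|_{L^2_t}$ and \eqref{kato} with $\sigma=\frac{\kappa-1}2$ give
\[
\|r^{-\frac\kappa2}P_\nu\phi\|_{L^2(C)}\lesssim\nu^{\frac\kappa2+s-1}\|\phi[0]\|_{\cH^{1-s}} .
\]
Convolution with $\varrho$ gains a factor $\langle\nu D\rangle^{-2}$, and $0<\frac\kappa2+s-1<1$. Summing in $\nu$,
\begin{equation}\label{lo}
\Big|\int_C\cL v\ (\varrho*\phi_g)\,dx\Big|\lesssim D^{1-s-\frac\kappa2}\Psi^{\frac12}\|\phi_g[0]\|_{\cH^{1-s}} .
\end{equation}

By \eqref{goodcone}, \eqref{hi}, and \eqref{lo}, the right side of \eqref{green} is a linear functional of $\phi_g[0]\in\cH^{1-s}$ with norm $o(1)$. On the other hand, every free wave $y$ satisfies
\[
\iint yg\,dx\,dt=\int\big(y_t\,\phi_g-y\,\partial_t\phi_g\big)\Big|_{t=0}dx,
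\]
and this pairing identifies $\cH^s$ with the dual of $\cH^{1-s}$. For large $D$, the Hahn--Banach theorem provides the required $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $d\ge4$]
Take $\tau$ in Proposition \ref{inside} so large that $\|z\|_{Y^s([\tau,\infty))}\le\epsilon_0$. Define
\[
\tilde u=w+z+y-\Box^{-1}(1_{\Gamma_\tau}N).
\]
Then $\tilde u=u$ on $\Gamma_\tau$, so $1_{\Gamma_\tau}N=1_{\Gamma_\tau}(f(\tilde u)-f(w))$.

The time slices of $\Gamma_\tau$ are balls. The indicator function of a ball is a bounded multiplier on $|\nabla|^{-\alpha}L^\rho$ when $1<\rho<\infty$ and $0\le\alpha<\frac1\rho$; see \cite{Strichartz}. By scaling, the bound does not depend on the radius. This applies with $\alpha=s-\frac12$ and $\rho=\rho_0'$. So $\tilde u\in Y^s([\tau,T])$ for every $T$, and by \eqref{str} and \eqref{chain},
\[
\|\tilde u\|_{Y^s([\tau,T])}\lesssim\epsilon_0+\|\tilde u\|_{Y^s([\tau,T])}^p .
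\]
By continuity in $T$, $\|\tilde u\|_{Y^s([\tau,\infty))}\lesssim\epsilon_0$. Thus $u\in L^{\rho_c}(\Gamma_\tau)$. Together with \eqref{outside}, this proves the theorem.
\end{proof}

\section{Scattering when $d=3$}
When $d=3$ we have $p>3$, and \eqref{sublinear} is not available. Instead we absorb part of the error into the potential energy. The part we absorb depends on the size of $v$. Note that now $\frac12<a<1$.

By truncating in frequency and in space, write $u[0]=v[0]+w[0]$, where
\[
v[0]\in C_c^\infty\times C_c^\infty,\qquad\sum_{|\alpha|\le2}\|\Omega^\alpha w[0]\|_{\cH^s}\le\epsilon_0 .
\]
Let $w$ solve \eqref{nlw} with data $w[0]$, and let $v=u-w$. In three dimensions \cite{LS},
\[
\sup_t\|\phi[t]\|_{\cH^s}+\|\phi\|_{\rho_c}+\|\phi\|_{L_t^{2/s}L_x^{2/(1-s)}}\lesssim\|\phi[0]\|_{\cH^s}+\|\Box\phi\|_{L_t^{2/(1+s)}L_x^{2/(2-s)}} .
\]
We have $\rho_c=2(p-1)$ and $|\Omega^2f(w)|\lesssim|w|^{p-1}|\Omega^2w|+|w|^{p-2}|\Omega w|^2$. So the small data iteration gives $\|\Omega^\alpha w[t]\|_{\cH^s}\lesssim\epsilon_0$ for all $t$ and all $|\alpha|\le2$. By Bernstein's inequality, \eqref{trace} with $\sigma=s$, and the embedding $H^2(S^2)\subset L^\infty(S^2)$, we get $|P_\nu w|\lesssim\epsilon_0\nu^a$ and $|w|\lesssim\epsilon_0r^{-a}$. Using $r^2\|g(r\,\cdot)\|^2_{L^2(S^2)}\lesssim\|g\|_{L^2_x}\|\nabla g\|_{L^2_x}$ in place of \eqref{trace},
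\[
|P_\nu w|+\nu^{-1}|\nabla_{t,x}P_\nu w|\lesssim\epsilon_0\,\nu^{a-1}r^{-1}.
\]
Also $|w|^{p+1}\lesssim r^{-2}w^2$. So $w$ satisfies \eqref{G}, by Hardy's inequality and the smoothing estimate.

For $y\ne0$, let $\omega(t,x,y)$ be the smooth projection of $w$ to frequencies at most $|y|^{1/a}$, and let $\omega(t,x,0)=0$. Summing the bounds above gives
\begin{equation}\label{omega}
|\omega|+r|\nabla_{t,x}\omega|\lesssim\epsilon_0|y|,\qquad r|w-\omega|\lesssim\epsilon_0|y|^{\frac{3-p}2}.
\end{equation}
Define
\[
g(t,x,y)=f(y+\omega)-f(y),\qquad H(t,x,y)=\int_0^yg(t,x,y')\,dy' .
\]
By \eqref{omega},
\begin{equation}\label{H}
|yg|+|H|+r|\nabla_{t,x}H|\lesssim\epsilon_0|y|^{p+1}.
\end{equation}

Now set $y=v(t,x)$. Then $\Box v+f(v)=-g+G_1$, where $G_1=f(v+\omega)+f(w)-f(v+w)$. Where $|w|\le|v|$, we have $|G_1|\lesssim|v|^{p-1}|w-\omega|+|w|^{p-1}|v|$. Where $|w|>|v|$, we have $|G_1|\lesssim|w|^{p-1}|v|$. In both cases,
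\begin{equation}\label{G1}
r^2G_1^2\lesssim\epsilon_0^2\Big(|v|^{p+1}+\frac{v^2}{r^2}\Big).
\end{equation}

\begin{proposition}\label{three}
Let $\kappa\in\{2-2s,1\}$. If $\epsilon_0$ is sufficiently small, then
\[
\sup_{t<T_+}\int r^\kappa|v|^{p+1}dx+\int_0^{T_+}\!\!\int r^{\kappa-1}|v|^{p+1}dx\,dt\lesssim\int r^\kappa e(v)\Big|_{t=0}dx<\infty .
\]
\end{proposition}
\begin{proof}
By Lemma \ref{approx} and Fatou's lemma, we may replace $w[0]$ by $P_{\le n}w[0]$. Since $f\in C^3$, regularity in $\cH^4$ persists, and $v$ is $C^2$.

Integrate \eqref{ident} over $Q_R\cap\{t\le T\}$. By \eqref{H},
\[
r^{\kappa+2}g\,\cL v=L\big(r^{\kappa+2}H(t,x,v)\big)+O\big(\epsilon_0r^{\kappa+1}|v|^{p+1}\big).
\]
So $g$ only changes the $|v|^{p+1}$ terms, in the bulk and on the boundary, by a factor $1+O(\epsilon_0)$. By \eqref{G1}, the contribution of $G_1$ is $O(\epsilon_0)\iint r^{\kappa-1}e(v)$.

Since $c_3=0$, the term $r^{\kappa-3}\psi^2$ is missing from the bulk of \eqref{ident}. We recover it from
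\[
L(r^{\kappa-2}\psi^2)+(2-\kappa)r^{\kappa-3}\psi^2=2r^{\kappa-2}\psi L\psi .
\]
Integrating this over the same region gives
\[
\iint r^{\kappa-3}v^2\lesssim\int r^{\kappa-2}v(0)^2dx+\iint r^{\kappa-1}(\cL v)^2 .
\]
The errors can now be absorbed. Let $R\to\infty$ and $T\to T_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $d=3$]
Proposition \ref{three} with $\kappa=2-2s$ shows that $u=v+w$ satisfies \eqref{G}. By Theorem \ref{crit}, $T_+=\infty$ and $v\in L^\infty+L^{\rho_c}$. Proposition \ref{three} with $\kappa=1$ gives $v\in L^{p+1}([0,\infty)\times\R^d)$. Since $p+1<\rho_c$, it follows that $v$, and hence $u$, belongs to $L^{\rho_c}([0,\infty)\times\R^d)$. Time reversal completes the proof.
\end{proof}

\end{document}
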